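\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,theorem}

\def\R{{\mathbb R}}
\def\S{{\mathbb S}}
\def\av#1{\langle #1\rangle}
\def\Re{\mathop{\rm Re}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\def\Proof{{\smallskip\noindent{\em Proof. }}}
\def\endProof{{\hfill$\bullet$\medskip}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
{\theorembodyfont{\normalfont\rmfamily}
\newtheorem{remark}[theorem]{Remark}}

\begin{document}

\title{Existence of multi-Skyrmions and of\\
Skyrmions invariant under polyhedral groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Skyrme energy in $\R^3$ attains its infimum in some degree $B$
with $2\le B\le7$. We also construct solutions of degrees $3$, $4$ and $7$ having
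the complete symmetry of the tetrahedron, of the cube and of the icosahedron.
\end{abstract}

\section{Introduction and main results}

We are concerned with the static configurations of Skyrme's model of nuclear
matter \cite{Sk}. These are maps $U:\R^3\to\S^3\subset\R^4$, and their energy is
$$
E(U)=\int_{\R^3}\Bigl(|\nabla U|^2+\sum_{i<j}|\partial_iU\wedge\partial_jU|^2\Bigr)dx.
\eqno\hbox{(Sk)}
$$
Any other choice of positive coupling constants reduces to this one by scaling.
A map of finite energy differs from a constant by an $L^6$ function. We fix
$N=(1,0,0,0)$ and work in the whole energy space
$$
X=\{U\in H^1_{\rm loc}(\R^3,\S^3)\,:\ E(U)<\infty,\ U-N\in L^6\}.
$$
If $D_U\,dx$ is the pull-back of the volume form of $\S^3$, then
$\deg U=\frac1{2\pi^2}\int D_U\,dx$ is an integer for all $U\in X$
(see \cite{EM}). It represents the number of nucleons. We set
$$
E_B=\inf\{E(U)\,:\ U\in X,\ \deg U=B\}.
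$$
A reflection shows that $E_{-B}=E_B$. The energy density is at least $6|D_U|$,
which gives Faddeev's bound \cite{Fa}
\begin{equation}\label{faddeev}
E_B\ge12\pi^2|B|,\qquad 12\pi^2=118.43\ldots
\end{equation}

It is known that $E_{\pm1}$ is attained (\cite{Es}, \cite{LY}). The model is
meant to describe nuclei, that is, minimizers with $|B|\ge2$, or
{\em multi-Skyrmions}. Their existence has been an open problem since Esteban's
work of 1986: one has to rule out that a minimizing sequence breaks up into
particles of degree one which drift apart. To our knowledge this had not been
achieved for any degree. Our first result shows that multi-Skyrmions do exist.

\begin{theorem}\label{thm1}
There are an integer $B$, with $2\le B\le7$, and a map $U\in X$ of degree $B$
such that $E(U)=E_B$. Moreover $E_B<135\,B$, whereas $E_1\ge136$. In particular,
$E_B<B\,E_1$.
\end{theorem}

Our approach comes from Brandolese's work \cite{Br} on the Navier--Stokes
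equations. He observed that a polynomial of low degree which is invariant under a
polyhedral group must be radial, and deduced that flows with such a symmetry decay
unusually fast, the icosahedron giving the best rate. We use the same cancellation
to build maps of unusually small energy. For the maps that we consider, the
angular distribution of the degree is governed by a polynomial on $\S^2$.
Icosahedral symmetry removes all the non-constant harmonics of this polynomial but
one, and so the distribution is close to uniform. This leads to $E_7<944$.
Faddeev's bound is too weak to conclude from there, and the second half of the
proof is an improvement of it by more than $14\%$ in degree one.

\bigskip
Numerical computations (\cite{BTC}, \cite{BS}) indicate that the Skyrmions of
degrees $3$, $4$ and $7$ have the shapes of regular polyhedra. We can prove that
solutions with these symmetries exist. Let $G$ be a finite subgroup of $O(3)$ and
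$\rho:G\to O(3)$ a homomorphism, acting on the last three coordinates of $\R^4$.
We say that $U$ is {\em equivariant\/} if $U(gx)=\rho(g)U(x)$ for all $g\in G$.
We call $U\in X$ a {\em weak solution\/} of the Skyrme equations if
$\frac{d}{d\epsilon}E(e^{\epsilon A}U)|_{\epsilon=0}=0$ for all
$A\in C_c^\infty(\R^3,so(4))$.

\begin{theorem}\label{thm2}
Let $G$ and $B$ be as follows.
\begin{enumerate}
\item $G={\bf T}_d$, the complete symmetry group of the tetrahedron, and $B=3$.
\item $G={\bf O}_h$, the complete symmetry group of the cube, and $B=4$.
\item $G={\bf Y}_h$, the complete symmetry group of the icosahedron, and $B=7$.
\end{enumerate}
In each case, for a suitable $\rho$, the energy attains its minimum among the
equivariant maps of degree $B$ in $X$. The minimizers are weak solutions of the
Skyrme equations, and their energies are smaller than $493$, $594$ and $944$,
respectively. None of them is a hedgehog, that is, a map of the form
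$(\cos f(|x|),\sin f(|x|)\,x/|x|)$ up to isometries.
\end{theorem}

\begin{remark}
It is expected that $E_B$ is attained for every $B$, and we do not prove this.
Theorem~\ref{thm1} does not tell which of the six degrees occurs. We do not claim
that the solutions of Theorem~\ref{thm2} are absolute minimizers, and we do not
study their regularity. The bound $E_1\ge136$ should be compared with the energy
of the best hedgehog of degree one, which is numerically close to $145.9$. No
numerical result is used in our proofs, and all the constants can be checked by
hand.
\end{remark}

The literature on the model is surveyed in \cite{MS}. Hedgehog solutions exist in
every degree (\cite{KL}, \cite{MT}), but their energy grows quadratically with the
degree. Esteban \cite{Es} reduced the existence of minimizers to strict binding
inequalities, and Lin and Yang \cite{LY} described the possible splittings of a
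minimizing sequence. The closest approach to these inequalities is that of Manton,
Schroers and Singer \cite{MSS}. They show that two distant solitons can be made to
attract each other, if the orders of their leading multipoles differ by at most
two. Their argument needs regularity at infinity, which is not known for minimizers
in $X$. We avoid this difficulty, as we never examine the tail of a minimizer.

Several of our tools are borrowed. The test maps come from the rational map ansatz
of Houghton, Manton and Sutcliffe \cite{HMS}, who found the three rational
functions used below and evaluated their energies numerically. Bounds which combine
the quartic term with a potential are due to Harland \cite{Ha} and to Adam and
Wereszczy\'nski \cite{AW}. There is no potential in (Sk), and we produce one from
Sobolev's inequality. That inequality was used for a related model in \cite{VK}.
The compactness arguments follow Lions \cite{Li}.

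\medskip
Section~\ref{sec2} collects what we need about the degree and about sequences of
bounded energy. Section~\ref{sec3} contains the lower bound. In section~\ref{sec4}
we describe the harmonics invariant under the three groups, and we reduce both
theorems to the existence of symmetric maps with small energy. These maps are
exhibited in section~\ref{sec5}.

\section{The degree and the splitting of bounded sequences}\label{sec2}

The facts in this section are essentially known (\cite{Es}, \cite{EM}, \cite{LY}).
We include short proofs, since we need them in a particular form. Note first that
the inequality between arithmetic and geometric means, applied to the singular
values of $\nabla U$, gives
\begin{equation}\label{L43}
\int|D_U|^{4/3}\,dx\le E(U).
\end{equation}

\begin{lemma}\label{lem-deg}
If $U\in X$ and $\chi$ is continuous on $\S^3$, then
$\int\chi(U)D_U\,dx=\deg U\int_{\S^3}\chi$.
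\end{lemma}

\Proof
We may assume that $\chi$ is smooth and has mean zero. Then
$\chi\,{\rm vol}=d\alpha$, where $\alpha$ is the restriction to $\S^3$ of a smooth
form $\sum g_{ab}\,dy_a\wedge dy_b$. The forms $dU_a\wedge dU_b$ are closed and
belong to $L^1\cap L^2$, and $g_{ab}(U)\in H^1_{\rm loc}$. Approximating
$g_{ab}(U)$ by smooth functions, we get $d(U^*\alpha)=U^*d\alpha$ in the sense of
distributions. Both $U^*\alpha$ and $U^*d\alpha$ are integrable. Testing against
a cut-off function at scale $R\to\infty$ gives $\int U^*d\alpha=0$.
\endProof

\begin{proposition}\label{prop-split}
Let $(U_n)\subset X$ have bounded energy and fixed degree $B$. After extraction of
a subsequence, there are finitely many sequences of points $x_n^0=0$,
$x_n^1,\ldots,x_n^I$, whose mutual distances tend to infinity, such that
$U_n(\cdot+x_n^i)$ converges weakly in $H^1_{\rm loc}$ to a map $U^i\in X$ and
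$$
\sum_i\deg U^i=B,\qquad\sum_iE(U^i)\le\liminf_nE(U_n).
$$
\end{proposition}

\Proof
By Sobolev's inequality, $U_n-N$ is bounded in $L^6$. Consider any sequence of
translates, still denoted by $U_n$, which converges to $U$ weakly in
$H^1_{\rm loc}$ and almost everywhere. The forms
$dU_{n,a}\wedge dU_{n,b}=d(U_{n,a}\,dU_{n,b})$ converge in the sense of
distributions, hence weakly in $L^2$. Therefore $U\in X$, and the energy in each
ball is lower semicontinuous. In the same way, the forms
$d(U_{n,a}\,dU_{n,b}\wedge dU_{n,c})$ converge in the sense of distributions,
hence weakly in $L^{4/3}$ by \eqref{L43}. It follows that, for every continuous
$\chi$,
\begin{equation}\label{weakdet}
\chi(U_n)D_{U_n}\rightharpoonup\chi(U)D_U\quad\hbox{weakly in }L^1_{\rm loc}.
\end{equation}

Fix a continuous $\chi$ of integral one, supported in $\{|y-N|>\sqrt2\}$. Let
$A_n=\{|U_n-N|>\sqrt2\}$ and $\varphi_n=(|U_n-N|-1)_+$. Then $|A_n|\le C$ and
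$\|\varphi_n\|_{H^1}\le C$. Divide $\R^3$ into unit cubes $Q$. Given $\eta>0$, say
that $Q$ is bad if $|A_n\cap Q|\ge\eta$, and good otherwise. There are at most
$C/\eta$ bad cubes. Sobolev's inequality in $Q$ gives
$|A_n\cap Q|^{1/3}\le C\|\varphi_n\|_{H^1(Q)}^2$, so that
$$
\sum_{Q\ \rm good}|A_n\cap Q|\le\eta^{2/3}\sum_Q|A_n\cap Q|^{1/3}\le C\eta^{2/3}.
$$
By \eqref{L43} and H\"older's inequality, the integral of $|\chi(U_n)D_{U_n}|$
over the good cubes is at most $C\eta^{1/6}$, with $C$ independent of $\eta$ and
$n$. We choose $\eta$ so that this is smaller than $1/2$.

After extraction, the bad cubes stay at bounded distance from finitely many
mutually diverging sequences $x_n^i$, among which we include $x_n^0=0$. We may
also assume that the corresponding translates converge. The inequality for the
energies follows from lower semicontinuity in the disjoint balls of radius $R$
centred at the $x_n^i$. For large $R$ these balls contain all the bad cubes. We
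apply Lemma~\ref{lem-deg} and \eqref{weakdet}, letting first $n\to\infty$ and then
$R\to\infty$. This gives $|B-\sum_i\deg U^i|\le1/2$, and the left-hand side is an
integer.
\endProof

\section{A lower bound for maps of non-zero degree}\label{sec3}

The proof of \eqref{faddeev} does not use the fact that $U$ tends to a constant at
infinity. We take this into account through the sharp Sobolev inequality \cite{Ta}
\begin{equation}\label{sob}
\int|\nabla\varphi|^2\ge S\|\varphi\|_6^2,\qquad S=3(\pi/2)^{4/3},
\end{equation}
which holds for all $\varphi\in L^6(\R^3)$ with $\nabla\varphi\in L^2$.

\begin{proposition}\label{prop-low}
If $U\in X$ and $\deg U\ne0$, then $E(U)>136$.
\end{proposition}

\Proof
Let $f\in[0,\pi]$ be the geodesic distance from $U$ to $N$, and set
$$
s=\sin(f/2)=\tfrac12|U-N|,\qquad a=|\nabla f|.
$$
Almost everywhere on $\{U=\pm N\}$ we have $\nabla U=0$. At the other points,
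choose an orthonormal frame of $T_U\S^3$ whose first vector is the gradient of the
distance to $N$. In this frame the rows of $\nabla U$ are $v_0=\nabla f$, $v_1$
and $v_2$, and the energy density is
$$
e=\sum_k|v_k|^2+\sum_{k<l}|v_k\times v_l|^2.
$$
If $a\neq0$, let $v_1'$, $v_2'$ be the projections of $v_1$, $v_2$ onto
$v_0^\perp$, and let $J=|v_1'\times v_2'|$. If $a=0$, let $J=0$. In both cases
$|D_U|=aJ$. We have $|v_1'|^2+|v_2'|^2\ge2J$ and $|v_1\times v_2|\ge J$, and also
$a^2=4|\nabla s|^2+s^2a^2$. Hence
\begin{equation}\label{dens}
e\ge4|\nabla s|^2+s^2a^2+2J+2Ja^2+J^2.
\end{equation}

Put $z=\frac23s^2$ and let $\kappa>0$ be a constant. The inequality
$\alpha^2+\beta^2\ge2\alpha\beta$ gives
\begin{align*}
s^2a^2+(1-z)J^2&\ge2s\sqrt{1-z}\;aJ,\\
2J+2(1-z)Ja^2&\ge4\sqrt{1-z}\;aJ,\\
2zJa^2+zJ^2+\kappa^4s^6&\ge2zJa^2+2\sqrt z\,\kappa^2s^3J
\ge4(\tfrac23)^{3/4}\kappa s^3\,aJ.
\end{align*}
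Adding these to \eqref{dens}, we obtain
$$
e\ge4|\nabla s|^2-\kappa^4s^6+
\Bigl((4+2s)\sqrt{1-z}+4(\tfrac23)^{3/4}\kappa s^3\Bigr)|D_U|.
$$
The coefficient of $|D_U|$ is a non-negative continuous function of $U$. Let
$t=\|s\|_6^2>0$. By \eqref{sob} and Lemma~\ref{lem-deg},
$$
E(U)\ge4St-\kappa^4t^3+K+L\kappa,
$$
where
$$
K=\int_{\S^3}(4+2s)\sqrt{1-z},\qquad L=4(\tfrac23)^{3/4}\int_{\S^3}s^3,
$$
and $s$, $z$ are now regarded as functions on $\S^3$. The choice
$\kappa=(L/4)^{1/3}/t$ yields
\begin{equation}\label{KL}
E(U)\ge K+4St+\frac{3(L/4)^{4/3}}{t}\ge K+12\Bigl(\frac{\pi L}{8}\Bigr)^{2/3}.
\end{equation}

It remains to estimate $K$ and $L$. The mean of $s^k$ over $\S^3$ is
$m_k=\frac2\pi\int_0^\pi\sin^k(f/2)\sin^2\!f\,df$. These Beta integrals satisfy
$$
m_0=1,\qquad m_1=\frac{32}{15\pi},\qquad m_{k+2}=\frac{k+3}{k+6}\,m_k.
$$
In particular $m_3=128/(105\pi)$, and
$$
12\Bigl(\frac{\pi L}8\Bigr)^{2/3}
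=12\sqrt{\tfrac23}\,\Bigl(\frac{128\pi^2}{105}\Bigr)^{2/3}
>12\times0.816\times5.25>51.4.
$$
Here we used $128\pi^2/105>12.03$ and $12.03^2>5.25^3$. Next, for
$0\le z\le\frac23$,
$$
\Bigl(1-\frac z2-\frac{z^2}8-\frac{z^3}8\Bigr)^2-(1-z)
=\frac{z^3}{64}\,(z^3+2z^2+9z-8)\le0.
$$
Thus $\sqrt{1-z}\ge1-s^2/3-s^4/18-s^6/27$, and
\begin{align*}
\frac K{2\pi^2}&\ge4\Bigl(1-\frac16-\frac5{288}-\frac7{864}\Bigr)
+\frac{64}{15\pi}\Bigl(1-\frac4{21}-\frac4{189}-\frac{64}{6237}\Bigr)\\
&=\frac{349}{108}+\frac{64}{15\pi}\cdot\frac{4853}{6237}>4.288.
\end{align*}
So $K>84.6$, and \eqref{KL} gives $E(U)>84.6+51.4=136$.
\endProof

\section{Polyhedral symmetry}\label{sec4}

\subsection{Invariant spherical harmonics}\label{sec41}

We write $\av{\cdot}$ for the mean over $\S^2$. In this subsection and in
section~\ref{sec5}, the operators $\nabla$ and $\Delta$ applied to functions on
$\S^2$ are those of the sphere. For each of the three groups we single out an
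invariant spherical harmonic $Y$, of degree $\ell$. We also record the smallest
cardinality $\nu$ of an orbit in $\S^2$.

\begin{enumerate}
\item
For ${\bf T}_d$, the group of the tetrahedron whose vertices are the points
$(\pm1,\pm1,\pm1)$ with an even number of minus signs, we have $\nu=4$. We take
$$
Y=\sqrt3\,x_1x_2x_3,\qquad\ell=3,\qquad Y\ge-1/3.
$$
\item
For ${\bf O}_h$, the group of the cube $[-1,1]^3$, we have $\nu=6$. We take
$$
Y=\tfrac58\bigl(x_1^4+x_2^4+x_3^4-\tfrac35\bigr),\qquad\ell=4,\qquad Y\ge-1/6.
$$
\item
For ${\bf Y}_h$ we have $\nu=12$. We place the vertices of the icosahedron at
$\pm e_0,\ldots,\pm e_5$, where $e_0=(0,0,1)$ and
$e_k=5^{-1/2}(2\cos\frac{2\pi k}5,2\sin\frac{2\pi k}5,1)$ for $k=1,\ldots,5$.
We take
$$
Y=\frac{35}{32}\Bigl(\sum_{k=0}^5(x\cdot e_k)^6-\frac67\Bigr).
$$
\end{enumerate}

The last case requires precise information. We obtain it from the following
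classical fact, which underlies the decay rates of \cite{Br} (see section~4.2
there): {\em a homogeneous polynomial of degree $2$ or $4$ which is invariant
under the rotations of the icosahedron is constant on $\S^2$}. We denote by $P_6$
the Legendre polynomial of degree $6$.

\begin{lemma}\label{lem-ico}
In the icosahedral case, $Y$ is a spherical harmonic of degree $\ell=6$. It
satisfies $Y\ge-3/20$, $\av{Y^2}=1/143$ and
\begin{equation}\label{Yexpl}
Y=\tfrac15P_6(x_3)+\tfrac{21}{40}\,x_3\Re(x_1+ix_2)^5.
\end{equation}
\end{lemma}

\Proof
Let $t_k=x\cdot e_k$. The sums $\sum t_k^2$ and $\sum t_k^4$ are invariant, so
they are equal on $\S^2$ to their means, $2$ and $6/5$. By the Cauchy--Schwarz
inequality, $\sum t_k^6\ge(6/5)^2/2=18/25$. This means that $Y\ge-3/20$.

The components of degrees $2$ and $4$ of $\sum t_k^6$ are invariant, and so they
vanish. The mean of this sum is $6/7$. Hence $Y$ is equal to its component of
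degree $6$. The leading coefficient of $P_6$ being $231/16$, we get
$Y=\frac5{66}\sum P_6(t_k)$. At a vertex, $\sum t_k^6=26/25$ and $Y=1/5$. The
addition theorem gives $\av{Y\,P_6(t_k)}=Y(e_k)/13$, whence
$\av{Y^2}=\frac5{66}\cdot\frac6{65}=\frac1{143}$.

Finally, $Y$ is even in $x_2$ and invariant under the rotation by $2\pi/5$ about
$e_0$. It is therefore a linear combination of the two harmonics in \eqref{Yexpl}.
The first coefficient is $Y(e_0)$. To find the second, use spherical coordinates
$(\theta,\phi)$: the coefficient of $\cos5\phi$ in $\sum t_k^6$ is
$\frac{12}{25}x_3\sin^5\theta$, and
$\frac{35}{32}\cdot\frac{12}{25}=\frac{21}{40}$.
\endProof

\subsection{Application to the Skyrme energy}

\paragraph{Absolute minimizers}
We first reduce Theorem~\ref{thm1} to a single upper bound.

\begin{corollary}\label{cor1}
If $E_7<944$, then the conclusions of Theorem~\ref{thm1} hold.
\end{corollary}

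\Proof
We claim that any $B\ne0$ with $E_B<\infty$ is a sum of non-zero integers $B_i$
such that each $E_{B_i}$ is attained and $\sum E_{B_i}\le E_B$. Apply
Proposition~\ref{prop-split} to a minimizing sequence. If just one of the maps
$U^i$ has non-zero degree, then it is a minimizer of degree $B$. Otherwise there
are at least two non-zero degrees $B_i=\deg U^i$, with $\sum B_i=B$ and
$\sum E_{B_i}\le E_B$. By \eqref{faddeev}, each of them satisfies
$E_{B_i}\le E_B-12\pi^2$. The claim follows by induction on the integer part of
$E_B/(12\pi^2)$.

For $B=7$ we get $\sum E_{B_i}<944<135\times7\le135\sum|B_i|$. So
$E_{B_i}<135|B_i|$ for some $i$. Proposition~\ref{prop-low} gives $E_1\ge136$,
which excludes $|B_i|=1$. Since $944<8\times12\pi^2$, inequality \eqref{faddeev}
gives $|B_i|\le7$. Composing with a reflection, we may assume that $B_i>0$.
\endProof

\paragraph{Equivariant minimizers}
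In a symmetric configuration, a particle can only escape to infinity together with
its whole orbit. This gives a simple criterion for compactness.

\begin{corollary}\label{cor2}
Let $G$ be one of the three groups and $\rho:G\to O(3)$ a homomorphism. Assume
that some equivariant map of degree $B$ in $X$ has energy smaller than $136\,\nu$.
Then $E$ attains its minimum among such maps, and every minimizer is a weak
solution.
\end{corollary}

\Proof
Apply Proposition~\ref{prop-split} to an equivariant minimizing sequence. Suppose
that $\deg U^i\ne0$ for some $i\ge1$. We may assume that $x_n^i/|x_n^i|$ converges
to some $\xi\in\S^2$. Choose $g_1,\ldots,g_\nu\in G$ such that the points $g_k\xi$
are distinct. For fixed $R$ and large $n$, the balls of radius $R$ centred at the
points $g_kx_n^i$ are disjoint, and $U_n$ has the same energy in each of them.
Hence $\liminf E(U_n)\ge\nu E(U^i)>136\,\nu$, a contradiction. Thus
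$\deg U^0=B$. As $U^0$ is equivariant, it is a minimizer.

The last assertion is the principle of symmetric criticality, which can be checked
directly. Let $U$ be a minimizer and $A\in C_c^\infty(\R^3,so(4))$. The gradient
of $e^{\epsilon A}U$ is the sum of $e^{\epsilon A}\nabla U$ and of a bounded,
compactly supported term. So $e^{\epsilon A}U\in X$, its energy is a $C^1$
function of $\epsilon$, and its degree is continuous in $\epsilon$, hence
constant. The derivative $\Lambda(A)$ of the energy at $\epsilon=0$ is linear in
$A$. It does not change if $A$ is replaced by $\rho(g)A(g^{-1}x)\rho(g)^{-1}$.
Therefore $\Lambda(A)=\Lambda(\bar A)$, where $\bar A$ is the average of these
fields over $G$. Since $e^{\epsilon\bar A}U$ is equivariant, $\Lambda(\bar A)=0$.
\endProof

\section{Examples of symmetric maps with small energy}\label{sec5}

We now construct the maps required by Corollaries~\ref{cor1} and~\ref{cor2}.
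On $\S^2$ we use the stereographic coordinate $\zeta$. With $w=|\zeta|^2$, it is
given by
$$
x_1+ix_2=\frac{2\zeta}{1+w},\qquad x_3=\frac{1-w}{1+w}.
$$
A rational function $p(\zeta)/q(\zeta)$ of degree $B$, in lowest terms, defines a
conformal map $n:\S^2\to\S^2$. Its Jacobian $b$ satisfies $b\ge0$ and $\av b=B$.
We have $\Delta=(1+w)^2\partial_\zeta\partial_{\bar\zeta}$ and
$b=\Delta\log(1+|p/q|^2)$ away from the poles. Consequently,
\begin{equation}\label{bh}
b=B+\Delta\log h,\qquad\hbox{where}\quad h=\frac{|p|^2+|q|^2}{(1+w)^B}.
\end{equation}

The function $h$ is a polynomial on $\S^2$ of degree at most $B$. For the three
rational functions of \cite{HMS}, the symmetry leaves room for only one
non-constant harmonic in $h$, namely the function $Y$ of section~\ref{sec41}. We
verify this directly.

\begin{enumerate}
\item
For $B=3$, let $p=i\sqrt3\,\zeta^2-1$ and $q=\zeta^3-i\sqrt3\,\zeta$. Then
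$|p|^2+|q|^2=(1+w)^3+2\sqrt3\,(1-w)\Im\zeta^2$, so that $h=1+Y$.
\item
For $B=4$, let $p=\zeta^4+2i\sqrt3\,\zeta^2+1$ and
$q=\zeta^4-2i\sqrt3\,\zeta^2+1$. Then
$|p|^2+|q|^2=2(1+12w^2+w^4)+4\Re\zeta^4$, so that
$h=1+x_1^4+x_2^4+x_3^4=\frac85(1+Y)$.
\item
For $B=7$, let $p=7\zeta^5+1$ and $q=\zeta^7-7\zeta^2$. Then
$$
(1+w)^6h=1-w+50w^2-50w^3+50w^4-w^5+w^6+14(1-w)\Re\zeta^5.
$$
Since $(1+w)^6P_6(x_3)=\sum_k(-1)^k\binom6k^2w^k$, formula \eqref{Yexpl} shows
that $h=\frac56(1+Y)$.
\end{enumerate}

In each case $h>0$ on $\S^2$, so $p/q$ does have degree $B$. By \eqref{bh}, the
Jacobian $b$ is invariant under $G$. For $g\in G$, the maps $n\circ g$ and $n$
thus pull back the round metric to the same tensor. Near a point where $b\neq0$
they differ by a local isometry of $\S^2$, that is, by an element $\rho(g)$ of
$O(3)$. By analyticity, $n\circ g=\rho(g)\,n$ everywhere. As $n$ is onto,
$\rho(g)$ is unique and $\rho$ is a homomorphism. This is the homomorphism of
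Theorem~\ref{thm2}.

\begin{lemma}\label{lem-I}
The number ${\cal I}=\av{b^2}$ is at most $27$, $32$ and $68$, for $B=3$, $4$ and
$7$ respectively.
\end{lemma}

\Proof
Let $H=1+Y$. By \eqref{bh},
\begin{equation}\label{bup}
0\le b=B-\ell(\ell+1)\frac YH-\frac{|\nabla Y|^2}{H^2}
\le B-\ell(\ell+1)\frac YH.
\end{equation}
For $B=3$ and $B=4$, the lower bounds on $Y$ give $b\le9$ and $b\le8$,
respectively. It then suffices to write ${\cal I}\le B\max b$.

For $B=7$ we multiply \eqref{bup} by $b$ and find ${\cal I}\le49-42\av{bY/H}$.
Since $\av Y=0$, we have $\av{Y/H}=-\av{Y^2/H}$. Using $b=7+\Delta\log H$ and
integrating by parts, we get
$$
-\av{bY/H}=7\av{Y^2/H}+\av{|\nabla Y|^2/H^3}.
$$
A second integration by parts, with $\Delta Y=-42Y$, gives
$$
\av{|\nabla Y|^2/H^3}=\tfrac12\av{\nabla Y\cdot\nabla(1-H^{-2})}
=21\av{Y^2(H^{-1}+H^{-2})}.
$$
By Lemma~\ref{lem-ico}, $H\ge17/20$ and $\av{Y^2}=1/143$. Therefore
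$$
{\cal I}\le49+\av{Y^2(1176\,H^{-1}+882\,H^{-2})}
\le49+\frac{1384+1221}{143}<68.
$$
\endProof

Consider now the equivariant map
$$
U(x)=\bigl(\cos f(r),\ \sin f(r)\,n(x/r)\bigr),\qquad r=|x|,\qquad
f(r)=2\arctan\bigl((R/r)^3\bigr).
$$
It belongs to $X$ and has degree $\pm B$, with a sign that depends only on the
orientation of $\S^3$. We fix the orientation so that the degree is $B$. The
singular values of $\nabla U$ are $|f'|$ and, twice, $\sqrt b\,\sin f/r$. This
gives the formula of \cite{HMS},
\begin{equation}\label{ansatz}
E(U)=4\pi\int_0^\infty\Bigl(r^2f'^2+2B(1+f'^2)\sin^2\!f
+{\cal I}\,\frac{\sin^4\!f}{r^2}\Bigr)dr.
\end{equation}
For our profile, $rf'=-3\sin f$ and $\sin f=2\tau^3/(1+\tau^6)$, where $\tau=r/R$.
Moreover,
$$
\int_0^\infty\frac{4\tau^6\,d\tau}{(1+\tau^6)^2}=\frac{2\pi}9,\qquad
\int_0^\infty\frac{16\tau^{10}\,d\tau}{(1+\tau^6)^4}=\frac{35\pi}{243}.
$$
Hence
$$
E(U)=4\pi\Bigl(\frac{2\pi}9(9+2B)R+\frac{35\pi}{243}\,\frac{18B+{\cal I}}R\Bigr),
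$$
and the best choice of $R$ yields
$$
E(U)=8\pi^2\Bigl(\frac{70\,(9+2B)(18B+{\cal I})}{2187}\Bigr)^{1/2}.
$$
By Lemma~\ref{lem-I}, the square root is smaller than $6.237$, $7.523$ and
$11.951$, for $B=3$, $4$ and $7$. Since $8\pi^2<78.957$, we obtain respectively
\begin{equation}\label{final}
E(U)<493,\qquad E(U)<594,\qquad E(U)<944.
\end{equation}

The last bound and Corollary~\ref{cor1} prove Theorem~\ref{thm1}. The three bounds
in \eqref{final} are smaller than the corresponding values $544$, $816$ and $1632$
of $136\,\nu$. So Corollary~\ref{cor2} provides the solutions of
Theorem~\ref{thm2}.

\medskip
It remains to check that these solutions are not hedgehogs. The energy of a
hedgehog with profile $f$ is given by \eqref{ansatz}, with $1$ in place of both
$B$ and ${\cal I}$. We normalize $f$ by $f(\infty)=0$. If the degree is $\pm B$,
then $\frac2\pi|\int_0^\infty f'\sin^2\!f\,dr|=B$, so $|f|$ takes all values in
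$(0,B\pi)$. By Hardy's inequality $\int r^2f'^2\,dr\ge\frac14\int f^2\,dr$, the
energy is at least
$$
4\pi\int_0^\infty\Bigl(\frac{f^2}4+2f'^2\sin^2\!f\Bigr)dr
\ge4\sqrt2\,\pi\int_0^{B\pi}t\,|\sin t|\,dt=4\sqrt2\,\pi^2B^2.
$$
For $B=3$, $4$ and $7$ this exceeds $502$, $893$ and $2735$, and so it exceeds the
bounds \eqref{final}. This completes the proof of Theorem~\ref{thm2}.

\end{document}
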